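\documentclass[a4paper,10pt]{scrartcl}
\usepackage{mathtools,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}\renewcommand{\i}{\mathrm i}\renewcommand{\d}{\,\mathrm d}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\bt}{{\boldsymbol t}}\newcommand{\cc}{{\mathsf c}}\newcommand{\one}{\mathbf 1}

\title{\large Anderson localization at all energies in the two-dimensional random conductance model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
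\maketitle

\begin{abstract}
We consider the Laplacian on $\Z^2$ with i.i.d.\ conductances in $(0,1)$ whose density is positive, continuous and polynomially bounded from both sides near zero. The main example is $\Pr[w\le a]=a^\gamma$ with an arbitrary $\gamma>0$. We prove that almost surely the whole spectrum is pure point, with exponentially decaying eigenfunctions, and that exponential dynamical localization holds on every compact interval in the interior of the spectrum. Consequently most Dirichlet eigenvectors in a large box are localized. This includes the phase $\gamma>1/4$, in which the first eigenvectors homogenize. The proof uses the traps of the environment as resonators. It combines a comparison of scattering energies, introduced by OpenAI for the Anderson model, with an observability estimate for traps, the logarithmic capacity of the plane and fractional moments.
\end{abstract}

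\tableofcontents

\section{Introduction}
The first Dirichlet eigenvectors of the random conductance Laplacian
\begin{align}
 (\mathcal L_{\boldsymbol w}f)(x)=\sum_{y\sim x}w_{xy}\bigl(f(y)-f(x)\bigr)\qquad(x\in\Z^d)
\end{align}
are well understood. Let $d\ge2$ and $\Pr[w\le a]=a^\gamma$. Flegel \cite{Fle16,Fle18} proved that for $\gamma<1/4$ each of them concentrates in one site as the box grows. For $\gamma>1/4$ they homogenize \cite{FHS}. Both results concern a fixed number of eigenvectors, whose eigenvalues tend to zero. They do not say whether a typical eigenvector is localized, nor what the spectral type of the operator on the whole lattice is.

We answer these two questions in the plane. The answer does not depend on $\gamma$:
\begin{align}
 d=2,\ \gamma\in(0,\infty)\ \Rightarrow\
 \begin{cases}\text{a.s.\ an orthonormal basis of exponentially decaying eigenfunctions,}\\
 \text{dynamical localization throughout the interior of the spectrum.}\end{cases}
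\end{align}
The operator describes the vibrations of a lattice with random springs. For this class of laws, the result therefore confirms the prediction \cite{JSS83,AALR79} that in a disordered elastic medium in two dimensions all waves of positive frequency are localized.

Sections \ref{s:model} and \ref{s:results} contain the model and the results. Section \ref{s:former} relates them to earlier work, and Section \ref{s:survey} surveys the proof. Section \ref{s:ports} collects deterministic facts on scattering matrices. In Section \ref{s:traps} we construct the traps, and in Section \ref{s:flow} we use them to show that a scale-dependent conductivity converges. Section \ref{s:vanish} shows that its limit is zero. We deduce localization in Section \ref{s:loc}.

\subsection{Model and main objects}\label{s:model}
The nearest-neighbor edges of $\Z^2$ carry i.i.d.\ conductances $w_e\in(0,1)$ with distribution function $F$. The following assumption is in force throughout.

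\begin{ass}\label{ass}
The function $F$ has a density $F'$ that is continuous and positive on $(0,1)$. There are $0<\gamma_1\le\gamma_2$ and $c,C>0$ such that $F'(a)\le Ca^{\gamma_1-1}$ on $(0,1)$ and $F'(a)\ge ca^{\gamma_2-1}$ on $(0,1/2]$.
\end{ass}

We write $H=-\mathcal L_{\boldsymbol w}$ on $\ell^2(\Z^2)$. Its spectrum is a.s.\ $[0,8]$, since $0\le H\le8$ and there are arbitrarily large boxes with all conductances arbitrarily close to one. Let $H^{(n)}$ be the operator in $B_n=[-n,n]^2\cap\Z^2$ with zero Dirichlet conditions, and let $\psi_k^{(n)}$ be its normalized eigenvectors. The symbol $|\cdot|$ denotes the maximum norm for positions and the Euclidean norm for other vectors.

\subsection{Main results}\label{s:results}

\begin{thm}[Spectral localization]\label{t:pp}
$\Pr$-a.s.\ the space $\ell^2(\Z^2)$ has an orthonormal basis of exponentially decaying eigenfunctions of $H$.
\end{thm}

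\begin{thm}[Dynamical localization]\label{t:dyn}
For every compact interval $J\subset(0,8)$ there are $c,C>0$ such that
\begin{align}\label{e:dyn}
 \E\Bigl[\sup_{|\phi|\le\one_J}\bigl|\langle\delta_x,\phi(H)\delta_y\rangle\bigr|\Bigr]\le C\mathrm e^{-c|x-y|}\qquad(x,y\in\Z^2),
\end{align}
where the supremum runs over Borel functions.
\end{thm}

The choice $\phi(\lambda)=\cos(t\sqrt\lambda)\one_J(\lambda)$ shows that the corresponding solutions of the wave equation $\partial_t^2u=\mathcal L_{\boldsymbol w}u$ stay localized for all times.

\begin{cor}[Dirichlet eigenvectors]\label{c:box}
For every $\delta>0$ there is $\ell<\infty$ such that, for all large $n$,
\begin{align*}
 \E\,\#\Bigl\{k\colon\max_{x}\sum_{y\colon|y-x|\le\ell}\psi_k^{(n)}(y)^2\ge1-\delta\Bigr\}\ge(1-\delta)|B_n|.
\end{align*}
\end{cor}
We prove these three statements in Section \ref{s:final}.

\begin{remark}[Scope]
The constants in \eqref{e:dyn} depend on $J$, so there is no conflict with homogenization at energies of order $n^{-2}$. We obtain no explicit bound on the localization length. The proof needs arbitrarily small conductances, so it does not cover uniformly elliptic laws. The slowly varying case $\gamma=0$ is not covered either.
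\end{remark}

\subsection{Comparison with former results}\label{s:former}
Localization for random wave operators of this type is known in dimension one \cite{DKS83}, at high frequencies \cite{Far87}, and near the edges of spectral gaps \cite{FK96}. Near the bottom of the spectrum, homogenization gives lower bounds on the localization length, see Duerinckx and Gloria \cite{DG}. We know of no earlier proof of localization in the whole spectrum for random conductances on $\Z^2$.

The closest work is the recent preprint of OpenAI \cite{OAI}. It obtains pure point spectrum for the Anderson model on $\Z^2$ with a uniformly distributed potential of any strength. Our strategy is taken from there. This includes hiding absorbing ports in rare resonant cells by means of a truncated Cauchy law, and the energy comparison of Lemma \ref{l:close}. It also includes the plan of Sections \ref{s:vanish} and \ref{s:loc}: a small first variation, a logarithmic profile, weak probes that are removed by shifting the disorder, a submean inequality, and finally fractional moments. Related identities for Cauchy potentials appear in \cite{Sab}.

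The theorem of \cite{OAI} does not apply to $H$, whose disorder is off-diagonal and has neither the uniform law nor, in general, a bounded density. The main new ingredient is Section \ref{s:traps}. The resonant cells of \cite{OAI} grow with the scale. We instead use traps of one fixed size, which are multi-site versions of those in \cite{Fle16}, and show that they detect every incoming wave uniformly in their depth. This rests on the fact that gradients sum to zero around plaquettes. No result of \cite{OAI} is used without proof.

\subsection{Survey on the proof}\label{s:survey}
We first pass from sites to edges. Orient the edges and let $D$ be the gradient, so that $H=D^\top WD$ with $W=\diag(w_e)$. Edges are identified with their midpoints and are called adjacent if they share a site. The resistances $r_e=1/w_e$ have a density $\rho$, continuous and positive on $(1,\infty)$, with
\begin{align}\label{e:rho}
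 \rho(r)\le Cr^{-1-\gamma_1}\quad(r>1),\qquad \rho(r)\ge cr^{-1-\gamma_2}\quad(r\ge2).
\end{align}
For $E>0$ put $T=-E^{-1}DD^\top$. On any finite edge set, the Woodbury formula gives
\begin{align}\label{e:dual}
 \bigl(\diag(r)+T\bigr)^{-1}=W-WD(D^\top WD-E)^{-1}D^\top W.
\end{align}
The null vectors of $\diag(r)+T$ are the currents $WD\psi$ of the eigenvectors $\psi$ at energy $E$. Let $G^{e,M}$ be the inverse of the restriction of $\diag(r)+T$ to the edges within distance $M$ of $e$. The main work is to prove the following estimate.

\begin{prop}\label{p:main}
Let $E\in(0,8)$ and $s\in(0,1/12]$. Then
\begin{align*}
 \lim_{M\to\infty}M^4\max_{M-1\le|e'-e|\le M}\E\,|G^{e,M}(e,e')|^s=0.
\end{align*}
\end{prop}

Giving some resistances a negative imaginary part creates ports. The squared scattering amplitudes between the ports form an electrical network. If the imaginary part of one port is replaced by a real Cauchy variable of the same width, the Dirichlet energy of this network decreases on average. Positive resistances cannot be Cauchy distributed, but inside a deep trap the resulting error is small.

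We close the ports in the order of increasing depth. The errors are summable, so the conductivity of the network converges. If the limit were positive, linear functions would be almost harmonic even for a group of ports that is almost isolated from all others. Such groups exist in dimension two, and Jensen's inequality gives a contradiction. Large annuli therefore transmit very little, and Proposition \ref{p:main} follows by putting many of them in series.

Until Section \ref{s:final}, the energy $E\in(0,8)$ is fixed. Constants may depend on $E$ and $F$.

\section{Ports and scattering matrices}\label{s:ports}
A \emph{system} consists of a finite set of edges of $\Z^2$ or of a torus, real values $v_e$, and a set of \emph{ports}. A port $a$ has an edge $e(a)$ and a width $\sigma_a\in(0,1]$. Each edge carries at most two ports. Let $Y$ be the matrix with columns $Y_a=\sqrt{\sigma_a}\,\delta_{e(a)}$, and put
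\begin{align*}
 A=\diag(v)+T-\i YY^\top,\qquad G=A^{-1},\qquad S=1+2\i Y^\top GY.
\end{align*}
In all our systems $v_e=r_e$ on edges without a port, where the $r_e$ have an absolutely continuous joint law. A null vector of $A$ vanishes at the ports, so it is a null vector of a restriction of $\diag(r)+T$. Hence $G$ exists a.s., simultaneously for all choices of the ports and of the values on their edges.

Since $G-G^*=2\i G^*YY^\top G$, the symmetric matrix $S$ is unitary, and $\|Y^\top GY\|\le1$. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm. For a function $f$ on the ports with values in $\R$ or $\R^4$, define
\begin{align*}
 M_a(f)=\sum_b|S_{ab}|^2|f_a-f_b|^2,\qquad Q_S(f)=\frac12\sum_aM_a(f).
\end{align*}
Functions on edges are also regarded as functions on ports, and as diagonal matrices. The bilinear form of $Q_S$ is $Q_S(f,\varphi)=\tr(\varphi f-\varphi SfS^*)$, summed over components.

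\begin{lem}\label{l:rank}
Suppose that two systems agree on an edge set $B$. Let $\partial B$ be the set of edges of $B$ adjacent to its complement. Then
\[
 \sum_{a,b\text{ in }B}\bigl||S_{ab}|^2-|S'_{ab}|^2\bigr|\le C(|B||\partial B|)^{1/2}.
\]
\end{lem}
\begin{proof}
The matrix $\one_BG'-G\one_B=G(A\one_B-\one_BA')G'$ has rank at most $C|\partial B|$. Since $S_{BB}$ and $S'_{BB}$ are contractions, $\|S_{BB}-S'_{BB}\|_2^2\le C|\partial B|$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

To \emph{close} a set $\mathcal C$ of ports of equal width $\sigma$ with \emph{shift} $\xi\in\R$ means to remove these ports and add $\xi$ to the values on their edges. By the Woodbury formula, the scattering matrix on the set $P$ of remaining ports is
\begin{align}\label{e:Sz}
 S_z=S_{PP}+S_{P\mathcal C}\,z(1-zS_{\mathcal{CC}})^{-1}S_{\mathcal CP},\qquad z=\frac{\xi+\i\sigma}{\xi-\i\sigma}.
\end{align}
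This rational function is unitary on the unit circle and analytic in the closed disc. If $\xi$ has the Cauchy density $\sigma/\pi(\xi^2+\sigma^2)$, then $z$ is uniform on the circle. We write $\oint$ for the average over the circle.

Let $\chi\colon\R\to[0,1]$ be smooth, compactly supported and equal to one near zero. We choose it in Section \ref{s:coupling}. Let $\nu_\sigma$ be the probability law with density $Z_\sigma^{-1}\chi(\xi)\sigma/\pi(\xi^2+\sigma^2)$. Note that $Z_\sigma\ge c$ for $\sigma\le1$.

\begin{lem}[cf.\ {\cite[Section 3]{OAI}}]\label{l:close}
Close one port $x$ with a shift of law $\nu_{\sigma_x}$, and let $\E_\xi$ be the average over this shift. Put $u=(S_{ax})_{a\ne x}$. Then $S_z=S_{PP}+\alpha uu^\top$ with a scalar $\alpha$, and with $\mu_x=\E_\xi\alpha$ we have
\begin{gather}
 \E_\xi|\alpha|^2\,|u|^2\le C,\qquad |\mu_x|\le C\min\Bigl(1,\frac{\sigma_x}{|1-S_{xx}|}\Bigr),\label{e:mu}\\
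 \E_\xi Q_{S_z}(f)\le Q_S(f)+2|\mu_x|M_x(f).\label{e:step}
\end{gather}
\end{lem}
\begin{proof}
If $u=0$, take $\alpha=0$. Otherwise $\alpha=z/(1-zS_{xx})$ and $\oint|\alpha|^2=(1-|S_{xx}|^2)^{-1}=|u|^{-2}$. This gives the first bound.

Write $\sigma=\sigma_x$, $g=G(e(x),e(x))$ and $\zeta=-\i\sigma-1/g$. Then $\im\zeta>0$, and partial fractions give
\begin{align*}
 \mu_x=\frac{\i}{2\pi Z_\sigma g}\,\frac{\Xi(\zeta)-\Xi(\i\sigma)}{\zeta-\i\sigma},\qquad\Xi(\zeta)=\int\frac{\chi(\xi)}{\xi-\zeta}\d\xi .
\end{align*}
Both $\Xi$ and $\Xi'$ are bounded in the upper half-plane. The second bound follows because $1/|g|=2\sigma/|1-S_{xx}|\le|\zeta-\i\sigma|+2$.

For \eqref{e:step} we may assume that $f$ is scalar and $f_x=0$. Expanding the trace gives
\[
 Q_{S_z}(f)-Q_S(f)=-2\re\bigl(\alpha\,u^\top fS_{PP}^*fu\bigr)-|\alpha|^2(u^*fu)^2,
\]
and $|u^\top fS_{PP}^*fu|\le|fu|^2=M_x(f)$.
\end{proof}

The next lemma is a form of the bound for dissipative resolvents in \cite{AENSS}.

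\begin{lem}\label{l:kolm}
For a contraction $B$, a matrix $X$ and a vector $u$,
\[
 \oint|X(1-zB)^{-1}u|^{1/2}\le C\|X\|_2^{1/2}|u|^{1/2}.
\]
\end{lem}
\begin{proof}
The function $\phi(z)=\langle u,(1-zB)^{-1}u\rangle$ has nonnegative real part in the disc. Hence $\oint|\phi|^{1/2}\le\sqrt2\oint\re\phi^{1/2}\le\sqrt2|u|$. Polarization gives the claim when $X$ is a row. In general, apply this case to $g^*X$ with a standard complex Gaussian vector $g$ and average over $g$.
\end{proof}

The last lemma shows that a function cannot be almost harmonic on an almost isolated set $I$ of ports, unless its energy there is small.

\begin{lem}\label{l:jensen}
Partition the ports into $I,\mathcal C,O$, and let $S_z$ be as in \eqref{e:Sz} with $P=I\cup O$. Assume that $\tau^2:=\|S_{\mathcal CP}\|_2^2\le1/2$ and $\theta:=\|S_{IO}\|_2\le1$. Let $\varphi$ and $\psi$ be supported on $I$ and $O$, with $|\varphi|\le l_-$, $|\psi|\le l_+$ and $l_-\le l_+$. Then $\Phi(z)=Q_{S_z}(\varphi+\psi,\varphi)$ satisfies
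\begin{align}
 \oint|\Phi|&\le2Q_S(\varphi)+Cl_-l_+(\tau^2+\theta^2),\label{e:J1}\\
 \exp\oint\log|\Phi|&\ge\tfrac12\bigl(Q_S(\varphi)-Cl_-^2\tau^2-Cl_-l_+\theta\bigr).\label{e:J2}
\end{align}
\end{lem}
\begin{proof}
On the circle,
\[
 |\Phi(z)|\le2Q_S(\varphi)+4l_-^2\|S_z-S_0\|_2^2+l_-l_+\|(S_z)_{IO}\|_2^2.
\]
By Parseval's identity, $\oint\|S_z-S_0\|_2^2=|P|-\|S_0\|_2^2=\tau^2$. This proves \eqref{e:J1}.

Extend $\Phi$ to the disc by $\Phi(z)=\tr\bigl(\varphi^2-\varphi S_z(\varphi+\psi)S_z^{-1}\bigr)$. Then $\Phi(z)\det S_z$ is analytic, and $|\det S_z|=1$ on the circle. By Jensen's inequality, the left side of \eqref{e:J2} is at least $|\Phi(0)\det S_0|$.

From $S_0^*S_0=1-S_{\mathcal CP}^*S_{\mathcal CP}$ we get $|\det S_0|^2\ge1-\tau^2$, and $S_0^{-1}-S_0^*$ has trace norm at most $2\tau^2$. So the terms of $\Phi(0)$ without $\psi$ equal $Q_S(\varphi)+O(l_-^2\tau^2)$. The term with $\psi$ is at most $Cl_-l_+\theta(\theta+2\tau^2)$ in modulus.
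\end{proof}

\section{Traps as hidden ports}\label{s:traps}

\subsection{Resonant traps}
Let $U=B_{n_0}$, with $n_0\ge1$ so large that the top eigenvalue $\lambda_U=4+4\cos(\pi/(2n_0+1))$ of the graph Laplacian of $U$ exceeds $E$. Put $r_*=\lambda_U/E>1$. If all edges inside $U$ have resistance $r_*$, the top eigenvalue is $E$. Since $U$ is bipartite, the Perron--Frobenius theorem shows that this eigenvalue is simple and that its eigenvector $\psi_*$ has strictly alternating signs. In particular, deleting any edge makes the top eigenvalue strictly smaller.

Let $\Theta$ be the set of edges with an endpoint in $U$. Fix an edge $p$ inside $U$ and an edge $e_*$ from the middle of a side of $U$ to a site $y_*\notin U$. Put $n_1=n_0+10$. Let $V$ be the set $B_{n_1+5}\setminus U$ without its four outer corners, and let $\Lambda$ be the set of edges with both endpoints in $V$. The sites of $V\cap B_{n_1+4}$ are called \emph{inner}.

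An \emph{$\epsilon$-trap} is the following state of $\Theta$. The resistances other than $r_p$ are independent and uniform on
\[
 [r_*,r_*+\epsilon]\ \text{ inside }U,\qquad[\epsilon^{-1},\epsilon^{-1}+1]\ \text{ on }e_*,\qquad[\epsilon^{-2},2\epsilon^{-2}]\ \text{ on the rest of }\Theta.
\]
Given these, $v_p$ is the value at $p$ that makes $\diag(v)+T$ singular on $\Theta$. While the trap is \emph{open}, $p$ has this value and a port of width $\epsilon^2$, also called $p$. Its true resistance is $r_p=v_p+\xi_p$, with an independent $\xi_p$ of law $\nu_{\epsilon^2}$.

\begin{lem}\label{l:trap}
As $\epsilon\to0$, uniformly in the resistances of the trap, $v_p$ is well defined and tends to $r_*$. Eliminating an open trap from $A$ by a Schur complement adds a matrix $-\i qq^\top+O(\epsilon)$ supported on $\Lambda$. This matrix depends only on the trap, and the real vector $q$ converges to a nonzero multiple of $\one_\Lambda D\delta_{y_*}$. For every port $b$ outside $\Theta$ we have $|S_{pb}|=2|q^\top GY_b|$.
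\end{lem}
\begin{proof}
First eliminate $\Theta\setminus\{p\}$. The block of the edges inside $U$ other than $p$ converges to an invertible matrix, since $E$ is not an eigenvalue after $p$ is deleted. On the edges leaving $U$, the inverse of $A|_{\Theta\setminus\{p\}}$ is therefore $\epsilon\delta_{e_*}\delta_{e_*}^\top+O(\epsilon^2)$. Thus $v_p\to r_*$, the entries on $\Lambda$ change by $O(\epsilon)$, and the new diagonal entry at $p$ is $-\i\epsilon^2$.

Let $j_*$ be the multiple of $D\psi_*$ on the edges inside $U$ with $j_*(p)=1$, extended by zero. The new entry between $e\in\Lambda$ and $p$ is $\epsilon q_e$, where $q_e=-T_{ee_*}(Tj_*)(e_*)+o(1)$. The number $(Tj_*)(e_*)$ is a nonzero multiple of the value of $\psi_*$ at the endpoint of $e_*$ in $U$, so it does not vanish. Eliminating $p$ gives the remaining claims.
\end{proof}

\subsection{The coupling}\label{s:coupling}
The \emph{cells} are the translates of the edge set $[-n_1,n_1)^2$ by $2n_1\Z^2$. Each cell has its own copies of $\Theta$ and $\Lambda$ and is contained in their union. No copy of $\Lambda$ meets a copy of $\Theta$. Edges outside all copies of $\Theta$ are \emph{ordinary}. All tori have a side $N\in2n_1\mathbb N$.

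Fix $p_1<1$ so close to one that \eqref{e:peierls} below holds. Let $\rho_0=(1-\delta)\rho\one_{[1+\delta,1/\delta]}$, with $\delta<1/4$ so small that $\int\rho_0\ge p_1$. Choose the support of $\chi$ so small that $\rho_1:=\rho_0*\nu_1\le\rho$, and inside $\{|\xi|<(r_*-1)/2\}$. The function $\rho_1$ is smooth and compactly supported in $(1,\infty)$. Both $\rho_0$ and $\rho_1$ are bounded, and bounded away from zero on $[2,3]$. We sample the environment independently over ordinary edges and copies of $\Theta$, as follows.

\begin{itemize}
\item An ordinary edge is \emph{smooth} with probability $\int\rho_0$. It then has $r_e=v_e+\xi_e$, where $v_e$ has density proportional to $\rho_0$ and $\xi_e$ has law $\nu_1$. It also has an exponential \emph{closing time} of rate $2$. These three variables are independent. Otherwise $r_e$ has density proportional to $\rho-\rho_1$.
\item For each $k\ge0$, with probability $c_0\mathrm e^{-k}$ a copy of $\Theta$ is an $\epsilon_k$-trap, where $\epsilon_k=\epsilon_0\mathrm e^{-\beta k}$. Its closing time is $k$ plus an independent exponential variable of rate $2$. With the remaining probability we sample from the law that makes the total density of the resistances equal to $\rho^{\otimes\Theta}$.
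\end{itemize}
We fix $\epsilon_0$ small enough for Lemmas \ref{l:trap} and \ref{l:obs}. By \eqref{e:rho} there is $m\ge1$ such that the true resistances of an $\epsilon$-trap have density at most $C\epsilon^{-m}\rho^{\otimes\Theta}$. So the construction is possible with $\beta=1/(2m)$ and a small $c_0>0$. The $r_e$ are then i.i.d.\ with density $\rho$.

A cell is \emph{active} if all edges of its set $\Lambda$ are smooth. Its ordinary edges are then called active too. Given times $\bt=(t_\cc)$ in $[0,\infty]$, one for each cell $\cc$, we define the \emph{system at time $\bt$}. In an active cell $\cc$, an ordinary edge with closing time greater than $t_\cc$ has the value $v_e$ and a port of width one, and a trap with closing time greater than $t_\cc$ is open. All other edges have their true resistances.

When the times increase, ports close one at a time with shifts $\xi_e$. The shifts of the open ports are independent of the current system and of all closing times. We write $t$ for the constant vector. At $t=\infty$ we obtain the true environment.

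\subsection{A trap detects every wave}

\begin{lem}\label{l:obs}
Consider an active cell in the system at time $\bt$, possibly with additional ports on smooth edges. Let $\E'$ be the conditional expectation over the current real values on $\Lambda$. For each port $b$ outside $\Lambda\cup\Theta$ there is $m_b\ge0$, depending only on the system outside $\Lambda\cup\Theta$, with the following properties.
\begin{enumerate}
\item[(i)] For each open port $x$ of the cell, $\E'\bigl[|\mu_x||S_{xb}|^2\bigr]\le C\sqrt{\sigma_x}\,m_b$.
\item[(ii)] If the cell has an open trap and $\epsilon_0$ is small enough, then $\E'|S_{pb}|^2\ge c\,m_b$.
\end{enumerate}
The constants do not depend on the depth of the trap or on the system outside.
\end{lem}
\begin{proof}
Under $\E'$ the values on $\Lambda$ are independent and bounded. Their densities are bounded, and bounded below on $[2,3]$. Define $\hat A$ by deleting $\Theta$ and giving each edge of $\Lambda$ the value zero and exactly one port, of width one. Let $\hat G=\one_\Lambda\hat A^{-1}\one_\Lambda$, $\hat u=\one_\Lambda\hat A^{-1}Y_b$ and $m_b=|\hat u|^2$. The matrix $\hat G$ is a symmetric contraction with $\im\hat G\ge0$.

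\emph{Proof of (i).} Let $g=G\delta_{e(x)}$ and $j=\hat A^{-1}Y_b$, and let $\mathcal O$ be the complement of $\Lambda\cup\Theta$. The rows of $A$ and $\hat A$ in $\mathcal O$ agree, so
\[
 g^\top Y_b=\sum_{e\in\mathcal O}\bigl(g_e(\hat Aj)_e-j_e(Ag)_e\bigr)=\sum_{e\in\mathcal O,\ e'\in\Lambda}T_{ee'}(g_ej_{e'}-j_eg_{e'}).
\]
For $e'$ adjacent to $\mathcal O$, the equations $(Ag)_{e'}=(\hat Aj)_{e'}=0$ express the sums over $e\in\mathcal O$ through values on $\Lambda$, with bounded coefficients. Hence
\[
 |S_{xb}|^2\le Cm_b\sum_{e\in\Lambda}\sigma_x|g_e|^2=\frac C2m_b\sum_{e\in\Lambda}\Bigl|\frac{\partial S_{xx}}{\partial v_e}\Bigr|.
\]
As a function of $v_e$, the entry $S_{xx}$ is constant or a M\"obius map. It therefore traces a circle in the closed unit disc at most once. The part of a circle within distance $y$ of $1$ has length at most $2\pi y$. By \eqref{e:mu}, $\int|\mu_x||\partial S_{xx}/\partial v_e|\d v_e\le C\sigma_x\log(2/\sigma_x)$, which proves (i).

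\emph{Proof of (ii).} Let $\zeta=(\zeta_e)_{e\in\Lambda}$ be the diagonal of $A-T$. By Lemma \ref{l:trap},
\[
 |S_{pb}|=2|q^\top(1+\hat GZ)^{-1}\hat u|,\qquad Z=\diag(\zeta+\i)-\i qq^\top+O(\epsilon).
\]
The determinant of $1+\hat GZ$ is bounded. By the equivalence of norms on polynomials of bounded degree, it suffices to show that the polynomial $\zeta\mapsto q^\top\operatorname{adj}(1+\hat GZ)\hat u$ has a coefficient of size at least $c|\hat u|$.

If this fails for all $c$ and $\epsilon_0$, we normalize $\hat u$ and pass to a limit in which $\epsilon=0$, $|\hat u|=1$ and the polynomial vanishes. We show that this is impossible. The following two properties pass to the limit, because they are linear conditions.
\begin{enumerate}
\item[(a)] If $j=\hat G\xi+\lambda\hat u$ with a vector $\xi$ and a scalar $\lambda$, there is a function $\phi$ on $V$ with $-\i j-\xi=D\phi$ on $\Lambda$ and $E\phi=D^\top j$ at the inner sites.
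\item[(b)] If $\omega$ is the unit flow around a plaquette in $\Lambda$, then $\hat G\omega=\i\omega$.
\end{enumerate}
Before the limit, (a) holds with $\phi=E^{-1}D^\top\hat A^{-1}(\xi+\lambda Y_b)$, and (b) holds since $D^\top\omega=0$.

At $\zeta\equiv-\i$ we have $\det(1+\hat GZ)=1-\i q^\top\hat Gq\ne0$. So $\mathcal G=(1+\hat GZ)^{-1}\hat G$ and $u=(1+\hat GZ)^{-1}\hat u$ are rational functions of $\zeta\in\mathbb C^\Lambda$. The matrix $\mathcal G$ is symmetric, $q^\top u\equiv0$, and $\partial u/\partial\zeta_e=-u_e\mathcal G\delta_e$. Let $\mathcal N=\{e\colon u_e\not\equiv0\}$. Differentiating $u_{e'}\equiv0$ for $e'\notin\mathcal N$ shows that $\mathcal G$ commutes with $\one_{\mathcal N}$. Differentiating $q^\top u\equiv0$ shows that $\mathcal Gq$ vanishes on $\mathcal N$.

Let $\omega$ be as in (b). Since $q$ is a gradient, $q^\top\omega=0$, and so $\mathcal G(\zeta\omega)=\omega$. Then $\omega'=\one_{\mathcal N}\omega$ also satisfies $\mathcal G(\zeta\omega')=\omega'$. It follows that $q^\top\omega'=(\mathcal Gq)^\top\zeta\omega'=0$, and hence $\omega'=\hat G(-\i\omega')$. By (a), the corresponding $\phi$ is constant, so $D^\top\omega'$ is constant on the inner sites. It vanishes away from the plaquette, hence at all inner sites.

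Thus two edges of a plaquette that meet at an inner site lie both in $\mathcal N$ or both outside. At each inner site, the plaquettes in $\Lambda$ link all incident edges of $\Lambda$. So the set $\Lambda^\circ$ of edges of $\Lambda$ with an inner endpoint is either disjoint from $\mathcal N$ or contained in it.

In the first case we apply (a) to $u=\hat u-\hat GZu$ and get $\zeta u=D\phi$. The left side vanishes on $\Lambda^\circ$. These edges connect all of $V$, because we removed the corners. So $\phi$ is constant and $u\equiv0$, which contradicts $|\hat u|=1$.

In the second case $g=\mathcal Gq=\hat G(q-Zg)$ vanishes on $\Lambda^\circ$, which contains the support of $q$. By (a), $\zeta g-q=D\phi$, where $\phi=0$ at all inner sites. Both endpoints of each edge in the support of $q$ are inner. So $q=0$, again a contradiction.
\end{proof}

\subsection{Layers of probes}
Let $\mathfrak d(e,e')$ be the least number of steps between two active edges on a path of adjacent edges from $e$ to $e'$. Call a cell good if it and its eight neighbors are active. Good cells form a finitely dependent percolation whose density tends to one as $p_1\to1$. A path that leaves the $3\times3$ block around a good cell, starting from that cell, makes a counted step in the block. For $p_1$ close to one, the Peierls argument therefore gives
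\begin{align}\label{e:peierls}
 \Pr\bigl[\mathfrak d(e,e')\le c|e-e'|\bigr]\le C\mathrm e^{-c|e-e'|}.
\end{align}

The \emph{layer} at scale $L$ is $\{L\le|e|\le2L\}$. It is \emph{regular} if the $\mathfrak d$-distance between $\{|e|\le L+1\}$ and $\{|e|\ge2L-1\}$ is at least $cL/2$. This has probability at least $1-C\mathrm e^{-c'L}$ and depends only on the edges within bounded distance of the layer. To put \emph{probes} of width $\eta\le1$ in a layer means to add a port of width $\eta$ to each of its smooth edges. Probes have no closing times.

\begin{lem}\label{l:layer}
Let $L$ be large. In (i) and (ii), let $\mathcal C$ be the probes of width $\eta$ in a regular layer, and let $I$ and $O$ be sets of ports in $\{|e|<L\}$ and $\{|e|>2L\}$.
\begin{enumerate}
\item[(i)] $\|S_{IO}\|_2\le C(\eta L)^{-1}\|S_{I\mathcal C}\|_2\|S_{\mathcal CO}\|_2$.
\item[(ii)] Let $\eta=1/L$. If two systems agree on $\{|e|\ge L\}$, then $\|S_{\mathcal CO}\|_2\le C\|S'_{\mathcal CO}\|_2$. If they agree on $\{|e|\le2L\}$, then $\|S_{\mathcal CI}\|_2\le C\|S'_{\mathcal CI}\|_2$.
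\item[(iii)] Add $\xi$, with $|\xi|\le1/L$, to the resistances of all smooth edges of the layer. Then the new law and the true law of the resistances have relative densities, in both directions, with second moment at most $C$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\vartheta$ be the $\mathfrak d$-distance to $\{|e|\le L+1\}$, divided by $cL/2$ and truncated at one. It changes only across steps between two edges with probes. Thus $[T,\vartheta]=Y_{\mathcal C}XY_{\mathcal C}^\top$ with $\|X\|\le C/(\eta L)$. If two systems agree on $\{|e|\ge L\}$, then
\[
 G\vartheta=\vartheta G'-GY_{\mathcal C}XY_{\mathcal C}^\top G'.
\]
For (i), take $G'=G$ and multiply by $Y_I^\top$ and $Y_O$. For (ii), multiply by $Y_{\mathcal C}^\top$ and $Y_O$ and use $\|Y_{\mathcal C}^\top GY_{\mathcal C}\|\le1$. The second half of (ii) follows in the same way with $1-\vartheta$.

In (iii), the density of an ordinary resistance becomes $\rho+\rho_1(\cdot-\xi)-\rho_1=(1+O(\xi))\rho$. Each of the $O(L^2)$ edges contributes a factor $1+O(\xi^2)$ to the second moments.
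\end{proof}

\section{Closing the ports}\label{s:flow}
In this section we work on a torus of side $N$, with probes in at most two disjoint layers. All constants are uniform in $N$ and in the probes. We write $Q_\bt$ for the energy of the system at time $\bt$. For a deterministic function $f$ on the edges, let $o_\cc$ be its oscillation on the set $\Lambda\cup\Theta$ of the cell $\cc$, and put $\mathcal E(f)=\sum_\cc o_\cc^2$.

\begin{lem}\label{l:init}
At time zero, $\E\sum_{e(a)=e,\,e(b)=e'}|S_{ab}|^2\le C\mathrm e^{-c|e-e'|}$.
\end{lem}
\begin{proof}
We use the Combes--Thomas argument with the weight $g=\alpha\mathfrak d(e',\cdot)$. The matrix $\mathrm e^gA\mathrm e^{-g}-A$ is supported on active edges, and has norm at most $1/2$ for a small $\alpha>0$. All active edges have ports of width one. For $u=\mathrm e^gGY_b$, the imaginary part of $\langle u,\mathrm e^gA\mathrm e^{-g}u\rangle=\langle u,Y_b\rangle$ gives $\frac12|Y^\top u|^2\le|Y^\top u|$. Hence $|S_{ab}|\le4\mathrm e^{-\alpha\mathfrak d(e,e')}$, and we conclude by \eqref{e:peierls}.
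\end{proof}

For $\bt\le\bt'$ we pass from $\bt$ to $\bt'$ along $t_\cc(y)=\min(\max(t_\cc,y),t'_\cc)$, $y\ge0$. Let $\operatorname{Err}(f)$ be the sum of $2|\mu_x|M_x(f)$ over all closures on this way, each term evaluated just before the closure. By \eqref{e:step},
\begin{align}\label{e:flow}
 \E Q_{\bt'}(f)\le\E Q_\bt(f)+\E\operatorname{Err}(f).
\end{align}
This remains true if $f$ depends on the system at time $\bt$ and on all closing times.

\begin{prop}\label{p:flow}
Let $f$ be deterministic. Then $\E Q_\bt(f)\le C\mathcal E(f)$ for all $\bt$. If $t\le\bt\le\bt'$, then $\E\operatorname{Err}(f)\le C\mathrm e^{-\beta t}\mathcal E(f)$.
\end{prop}
\begin{proof}
Consider a cell $\cc$ whose time is running and equals $y$. Put $m=\sum_bm_b|f_b-f(p)|^2$ if the cell is active, and $m=0$ otherwise. This variable is independent of the state of $\Theta$ and of the closing times in the cell. For a port $x$ of the cell,
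\[
 M_x(f)\le2\sum_{b\text{ outside }\Lambda\cup\Theta}|S_{xb}|^2|f_b-f(p)|^2+3o_\cc^2.
\]
An ordinary port closes with intensity at most $2\mathrm e^{-2y}$. A trap of level $k\le y$ closes with intensity $2c_0\mathrm e^{-k}\mathrm e^{-2(y-k)}$, and it has $\sqrt\sigma=\epsilon_0\mathrm e^{-\beta k}$. Since $\beta<1$, Lemma \ref{l:obs}(i) shows that the cell contributes to $\E\operatorname{Err}(f)$ at a rate of at most
\[
 C\mathrm e^{-(1+\beta)y}\,\E m+C\mathrm e^{-y}o_\cc^2 .
\]
An active cell has an open trap with probability at least $c\mathrm e^{-y}$. Lemma \ref{l:obs}(ii) thus gives $\mathrm e^{-y}\E m\le C\,\E[M_p(f);p\text{ open}]$. We sum over the cells and use $\sum_aM_a=2Q$. The total rate is at most
\[
 C\mathrm e^{-\beta y}\bigl(\E Q_{\bt(y)}(f)+\mathcal E(f)\bigr).
\]
By Lemma \ref{l:init}, $\E Q_0(f)\le C\mathcal E(f)$. Gronwall's inequality and \eqref{e:flow} give the first claim. Integrating the rate over $y\ge t$ gives the second.
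\end{proof}

As a substitute for linear functions we use $h(e)=\frac N{2\pi}(\mathrm e^{2\pi\i e_1/N},\mathrm e^{2\pi\i e_2/N})\in\R^4$, where $(e_1,e_2)$ is the midpoint of $e$. The distance $|h_a-h_b|$ is comparable to the torus distance, and $\mathcal E(h)\le CN^2$.

\begin{lem}\label{l:tail}
At a constant time $t<\infty$, the sum $n_\ell=\sum_{|h_a-h_b|>\ell}|S_{ab}|^2$ satisfies $\E n_\ell\le C_tN^2\ell^{-3}$ for all $\ell>0$. In particular, pairs at distance greater than $\ell$ contribute at most $C_tN^2/\ell$ to $\E Q_t(h)$.
\end{lem}
\begin{proof}
Let $X_{ab}=\overline{S_{ab}}\,\one\{|h_a-h_b|>\ell\}$. By \eqref{e:mu}, closing $x$ increases $n_\ell$ on average by at most
\[
 C|(SXS)_{xx}|+C\sum_{a\colon|h_a-h_x|>\ell/2}|S_{ax}|^2.
\]
Choose a smooth $g\colon\R^4\to[0,1]$ that equals one on the ball of radius $1/4$ and vanishes outside the ball of radius $1/2$. Put $\tilde S_{ab}=S_{ab}\,g((h_a-h_b)/\ell)$. By Fourier inversion, $\tilde S$ is an integral of unitary conjugates of $S$ against $\hat g$, so $\|\tilde S\|\le C$. The diagonal of $\tilde SX\tilde S$ vanishes. Therefore $\sum_x|(SXS)_{xx}|$ is bounded by the trace norm of $(S-\tilde S)XS+\tilde SX(S-\tilde S)$, and hence by $C\|S-\tilde S\|_2\|X\|_2\le Cn_{\ell/4}$.

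Given the past, each port closes at rate at most $2$. Thus $\partial_t\E n_\ell\le C\,\E n_{\ell/4}$. Apply Gronwall's inequality to $\sup_\ell\ell^3\E n_\ell$, which at time zero is at most $CN^2$ by Lemma \ref{l:init}.
\end{proof}

For a square $B$ made of cells, let $Q^\ell(B)=\frac12\sum|S_{ab}|^2|e(a)-e(b)|_2^2$. The sum runs over the pairs of ports in $B$ at distance at most $\ell$.

\begin{lem}\label{l:kappa}
There are numbers $\kappa_t^\ell$, increasing in $\ell$ to a finite $\kappa_t$, with the following properties. In (i) and (ii) the widths of the probes, if there are any, tend to zero.
\begin{enumerate}
\item[(i)] Let all cells of a square $B$ of side $n$ have time $t$. Then $n^{-2}Q^\ell(B)\to\kappa_t^\ell$ in $L^1$ as $n\to\infty$, uniformly in the system outside $B$.
\item[(ii)] $N^{-2}\E Q_t(h)\to\kappa_t$ as $N\to\infty$.
\item[(iii)] The limit $\kappa=\lim_{t\to\infty}\kappa_t$ exists and is finite.
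\end{enumerate}
\end{lem}
\begin{proof}
Tile $B$ by squares of side $m$, up to a boundary strip, and replace each square by the system consisting of that square alone. By Lemma \ref{l:rank}, this changes $n^{-2}Q^\ell(B)$ by at most $C_\ell(m^{-1/2}+m/n)$. For fixed $m$, the effect of the probes on an isolated square tends to zero in $L^1$, by dominated convergence. Without probes, the contributions of the squares are bounded, identically distributed and finitely dependent. By the law of large numbers, $n^{-2}Q^\ell(B)$ is asymptotically within $C_\ell m^{-1/2}$ of a constant that depends only on $t,\ell,m$. These constants form a Cauchy sequence in $m$, which proves (i).

Part (ii) follows from (i), applied to the whole torus, and Lemma \ref{l:tail}. By Proposition \ref{p:flow}, $\kappa_t\le C$ and $\kappa_{t'}\le\kappa_t+C\mathrm e^{-\beta t}$ for $t'\ge t$. This gives (iii).
\end{proof}

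\section{Vanishing of the conductivity}\label{s:vanish}

\begin{prop}\label{p:zero}
We have $\kappa=0$.
\end{prop}
\begin{proof}
Suppose that $\kappa>0$. We choose parameters in the order $K$, $\varepsilon$, $t$, $L$, $t'$, $N$. The number $\varepsilon$ is small and all the others are large, each depending on the previous ones. Put $L_-=L/K$ and $L_+=KL$, where $L_+\in2n_1\mathbb N$ and $N\in10L_+\mathbb N$.

Let $x_j$ run through the points of $10L_+\Z^2$ in the torus, with $x_0=0$. Define $\bt$ by giving the time $t'$ to the cells whose center has distance in $(L_-,L_+]$ from some $x_j$, and the time $t$ to all other cells. Let $I_j$ be the set of ports in the cells with center within distance $L_-$ of $x_j$, and put $\varphi_j=(h-h(x_j))\one_{I_j}$. Let $\mathcal A_j$ be the event that all closing times in the cells with center within distance $L_+$ of $x_j$ are at most $t'$. Then $\Pr[\mathcal A_j]\to1$ as $t'\to\infty$. There are no probes until Step 3.

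\emph{Step 1: $h$ is almost harmonic.} For $\lambda\in(0,1]$ put
\[
 h'=h-\lambda\sum_j\one_{\mathcal A_j}\operatorname{sign}\bigl(Q_\bt(h,\varphi_j)\bigr)\varphi_j .
\]
On $\mathcal A_j$ the annulus around $I_j$ contains no ports. So the increments of $h'-h$ between any two ports are at most $C\lambda|h_a-h_b|$. Consequently $Q_\bt(h'-h)\le C\lambda^2Q_\bt(h)$ and $\operatorname{Err}(h')\le C\operatorname{Err}(h)$. Moreover, $h'=h$ on the ports that are open at the constant time $t'$.

We apply \eqref{e:flow} to $h$ from $t$ to $\bt$, and to $h'$ from $\bt$ to $t'$. With Proposition \ref{p:flow} this gives
\[
 \E Q_{t'}(h)\le\E Q_t(h)-2\lambda\sum_j\E\bigl[|Q_\bt(h,\varphi_j)|;\mathcal A_j\bigr]+C(\lambda^2+\mathrm e^{-\beta t})N^2.
\]
The $(N/10L_+)^2$ summands are equal by periodicity. We write $\varphi=\varphi_0$ and $I=I_0$, use Lemma \ref{l:kappa}, and optimize in $\lambda$. For large $N$ we obtain
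\begin{align}\label{e:harm}
 \E\bigl[|Q_\bt(h,\varphi)|;\mathcal A_0\bigr]\le\delta(t)L_+^2.
\end{align}
Here and below, $\delta(t)>0$ depends only on $t$ and tends to zero as $t\to\infty$.

\emph{Step 2: truncation.} Let $f$ be a $C/L_+$-Lipschitz function that equals zero for $|e|\le2L_+$ and one for $|e|\ge3L_+$, so that $\mathcal E(f)\le C$. Split its energy as $Q=Q^{\le}+Q^{>}$, according to whether a pair has distance at most $\ell=L_+^{1/6}$ or not. By Lemma \ref{l:tail} and periodicity, $\E Q_t^>(f)\le C_t/\ell$.

The systems at times $t$ and $\bt$ agree on $\{\frac32L_+\le|e|\le\frac72L_+\}$. Lemma \ref{l:rank} thus gives $|Q_\bt^\le(f)-Q_t^\le(f)|\le C\ell^2L_+^{-1/2}$. Since $\E Q_\bt(f)\le\E Q_t(f)+C\mathrm e^{-\beta t}$, it follows for large $L$ that, at time $\bt$,
\[
 \E\sum_{a\in I,\ |e(b)|>4L_+}|S_{ab}|^2\le\E Q_\bt^>(f)\le C\mathrm e^{-\beta t}.
\]
By periodicity and Proposition \ref{p:flow}, also $\E\sum_{a\in I}M_a(h)\le CL_+^2$.

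Let $\psi$ equal $h-h(0)$ on the ports outside $I$ with $|e(b)|\le4L_+$, and zero on all other ports. By the Cauchy--Schwarz inequality, replacing $h$ by $\varphi+\psi$ in \eqref{e:harm} costs at most $CL_-L_+\mathrm e^{-\beta t/2}$.

Let $\bt^\circ$ be obtained from $\bt$ by setting the times in the annulus around $x_0$ to $\infty$. The two systems coincide on $\mathcal A_0$. Hence
\begin{align}\label{e:small}
 \Pr\bigl[|Q_{\bt^\circ}(\varphi+\psi,\varphi)|>\varepsilon L_-^2\bigr]\le\delta(t)K^4/\varepsilon+\Pr[\mathcal A_0^{\rm c}],
\end{align}
and our order of choices makes the right side as small as we wish.

\emph{Step 3: the inner ports are almost isolated.} Add to the system at time $\bt^\circ$ the probes $\mathcal C$ of width $\eta=K^2/L$ in the layer at scale $L$. Let $S$ be its scattering matrix and $O$ the set of ports outside $I\cup\mathcal C$. We use the notation of Lemma \ref{l:jensen}, with $l_\pm=CL_\pm$.

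Let $f$ equal one on the layer and zero for $|e|\le2L_-$ and for $|e|\ge L_+/2$. In between, let it be affine in $\log|e|$. In dimension two, $\mathcal E(f)\le C/\log K$. By Proposition \ref{p:flow},
\[
 \E\tau^2\le\E Q_S(f)\le C/\log K .
\]
If the layer is regular, Lemma \ref{l:layer}(i) gives $\theta\le C\tau^2/K^2$. Next choose $\ell$ with $\kappa_t^\ell\ge3\kappa/4$. By Lemma \ref{l:kappa}(i), $Q_S(\varphi)\ge\kappa L_-^2$ with probability tending to one as $L\to\infty$. For large $K$, Lemma \ref{l:jensen} therefore shows that, with probability at least $3/4$,
\begin{align}\label{e:good}
 Q_S(\varphi)\ge\kappa L_-^2,\qquad\oint|\Phi|\le CK^2Q_S(\varphi),\qquad\exp\oint\log|\Phi|\ge\tfrac14Q_S(\varphi).
\end{align}

\emph{Step 4: the contradiction.} Closing the probes with shift $\xi$ produces the system at time $\bt^\circ$ with $\xi$ added on the smooth edges of the layer. At time $\bt^\circ$ the variables of the layer are independent of the system outside it, because all nearby cells have time $\infty$. By Lemma \ref{l:layer}(iii), the Cauchy--Schwarz inequality and \eqref{e:small}, we can arrange that $\Pr[|\Phi(z)|>\varepsilon L_-^2]\le1/8$ for every $|\xi|\le1/L$.

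With probability at least $3/4$, we then have $|\Phi|\le\varepsilon L_-^2$ for at least half of these $\xi$. The corresponding set of $z$ has measure at least $\varpi=1/(2\pi K^2)$. This event intersects \eqref{e:good}. Take an environment in the intersection and a subset of measure exactly $\varpi$. Concavity of the logarithm on the complement of that subset gives
\[
 \tfrac14Q_S(\varphi)\le(\varepsilon L_-^2)^\varpi\bigl(2CK^2Q_S(\varphi)\bigr)^{1-\varpi}.
\]
Hence $1\le8CK^2(\varepsilon/\kappa)^\varpi$. This is false if $\varepsilon$ is small in terms of $K$ and $\kappa$.
\end{proof}

Now consider the true environment on $\{L\le|e|\le8L\}$. Put probes $\mathcal C$ of width $1/L$ in the layer at scale $L$, and probes $\mathcal C'$ of width $1/(4L)$ in the layer at scale $4L$. Let $\tau_L=\|S_{\mathcal{CC}'}\|_2$ if both layers are regular, and $\tau_L=0$ otherwise. Two applications of Lemma \ref{l:layer}(ii) show the following. If both layers are regular, every system $S'$ that agrees with this one on $\{L\le|e|\le8L\}$ satisfies
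\begin{align}\label{e:local}
 c\,\tau_L\le\|S'_{\mathcal{CC}'}\|_2\le C\tau_L.
\end{align}

\begin{cor}\label{c:tau}
$\E\tau_L^2\to0$ as $L\to\infty$.
\end{cor}
\begin{proof}
Take a torus of side $N\in[20L,21L]$ with these probes. Let $f$ be $C/L$-Lipschitz, zero on one layer and one on the other. By \eqref{e:local} and Proposition \ref{p:flow}, for every $t$,
\[
 c\,\E\tau_L^2\le\E Q_\infty(f)\le\E Q_t(f)+C\mathrm e^{-\beta t}\le CN^{-2}\E Q_t(h)+C\mathrm e^{-\beta t}.
\]
Let $L\to\infty$ and then $t\to\infty$, using Lemma \ref{l:kappa}(ii) and Proposition \ref{p:zero}.
\end{proof}

\section{Localization of the eigenvectors}\label{s:loc}
We use the a priori bound of Aizenman and Molchanov \cite{AM93}, see also \cite[Ch.~8]{AW}. Let $G$ be the inverse of the sum of $\diag(r)$ and a fixed real symmetric matrix, and let $s<1$. Averaging over $r_e$ and $r_{e'}$ alone gives
\begin{align}\label{e:AM}
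 \E_{r_e,r_{e'}}|G(e,e')|^s\le C(s,\|\rho\|_\infty).
\end{align}

\subsection{Proof of Proposition \ref{p:main}}
We may assume that $e$ is incident to the origin. Let $n$ be the largest integer with $4^{2n+1}\le M$. Add ports of width one at $e$ and $e'$. Let $G'$ be the Green function with the first of these ports, and $G''$ the one with both. By the resolvent identity,
\[
 G^{e,M}(e,e')=\bigl(1-\i G^{e,M}(e,e)\bigr)\bigl(1-\i G'(e',e')\bigr)G''(e,e').
\]
Each of the two diagonal entries has the form $1/(r-\zeta)$, where $r$ is the resistance of that edge and $\zeta$ does not depend on it. So both have bounded moments of order $1/4$. By H\"older's inequality, it suffices to show that $\E|G''(e,e')|^{1/4}$ decays faster than any exponential in $n$.

For $n\le j\le2n$, let $\mathcal C_j$ be the probes of width $4^{-j}$ in the layer at scale $4^j$. Let $\xi_j$ be independent and uniform on $[-4^{-j},4^{-j}]$. Put $\mathcal C_{n-1}=\{e\}$. For $n-1\le j\le 2n$, let $S^{(j)}$ be the scattering matrix when each $\mathcal C_k$ with $k>j$ is closed with shift $\xi_k$ and the others are open. Define
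\[
 X_j=\|S^{(j)}_{\mathcal C_j,e'}\|_2\le1.
\]
With probability at least $1-C\exp(-c4^n)$ all layers are regular, and we work on this event. Formula \eqref{e:Sz} expresses $S^{(j)}_{\mathcal C_j,e'}$ through $S^{(j+1)}$ as a sum of two terms. We bound the first by Lemma \ref{l:layer}(i). We bound the second by Lemma \ref{l:kolm}, since the density of $\xi_{j+1}$ is at most $\pi$ times the Cauchy density. This gives
\[
 \E_{\xi_{j+1}}X_j^{1/2}\le C\bigl\|S^{(j+1)}_{\mathcal C_j\mathcal C_{j+1}}\bigr\|_2^{1/2}X_{j+1}^{1/2}.
\]
The norm on the right is at most one for $j=n-1$. For $j\ge n$ it is at most $C\tau_{4^j}$ by \eqref{e:local}, and this bound does not involve the shifts. For large $n$, the $\tau_{4^j}$ with even $j$ are independent, and so are those with odd $j$. By the Cauchy--Schwarz inequality,
\[
 \E X_{n-1}^{1/2}\le C^n\prod_{j=n}^{2n-1}(\E\tau_{4^j})^{1/2}+C\exp(-c4^n).
\]
By Corollary \ref{c:tau}, this decays faster than any exponential in $n$. Finally, $X_{n-1}$ equals $2|G''(e,e')|$ in the shifted environment. Lemma \ref{l:layer}(iii), applied to each layer, gives $\E|G''(e,e')|^{1/4}\le C^n(\E X_{n-1}^{1/2})^{1/2}$. \qed

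\subsection{Proofs of Theorems \ref{t:pp} and \ref{t:dyn} and of Corollary \ref{c:box}}\label{s:final}
The remaining steps adapt the standard arguments of \cite{ASFH} and \cite[Ch.~7]{AW}. Fix a compact interval $J\subset(0,8)$ and put $s=\min(\gamma_1,1)/12$. Restrict $D$ to functions supported in $B_n$ and to the edges that meet $B_n$. Then $D^\top WD=H^{(n)}$, the matrix $T$ changes only at the boundary, and \eqref{e:dual} still holds. Let $G=G(E)$ be its left side. For positions $x,y$ write $d_n(x,y)=\min(|x-y|,n-|x|)$.

\emph{Exponential decay of fractional moments.} We claim that, uniformly in $n$ and $E\in J$,
\begin{align}\label{e:FM}
 \E|G(e,e')|^s\le C\mathrm e^{-c\,d_n(e,e')}.
\end{align}
Let $d_n(e,e')>M+3$. Let $B^+$ consist of the edges within distance $M$ of $e$ and their neighbors. Let $G^+$ be the Green function of the complement of $B^+$. Two resolvent identities give
\[
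 G(e,e')=\sum G^{e,M}(e,e_1)\,T_{e_1e_2}\,G(e_2,e_3)\,T_{e_3e_4}\,G^+(e_4,e').
\]
There are $O(M^2)$ terms, with $M-1\le|e_1-e|\le M$ and $e_4$ adjacent to $B^+$. The two outer factors are independent, and neither depends on $r_{e_2}$ or $r_{e_3}$. By \eqref{e:AM},
\begin{align}\label{e:iter}
 \E|G(e,e')|^s\le CM^2\max_{e_1}\E|G^{e,M}(e,e_1)|^s\,\max_{e_4}\E|G^+(e_4,e')|^s.
\end{align}
Furthermore, $G^+(e_4,e')=G(e_4,e')+\sum G^+(e_4,e_5)T_{e_5e_6}G(e_6,e')$, with $O(M)$ terms and $e_6\in B^+$.

To decouple the last product, note that \eqref{e:rho} gives $\E|ar+b|^{\pm4s}\le C\max(|a|,|b|)^{\pm4s}$ for real $a,b$. By iteration, $\E|P|^{\pm4s}\le C\|P\|^{\pm4s}$ for each polynomial $P$ that is affine in each of two resistances, where $\|P\|$ is the largest modulus of a coefficient. As a function of $r_{e_4}$ and $r_{e_5}$, the entry $G(e_6,e')$ is a quotient of two such polynomials. Its conditional moments therefore satisfy $(\E|G|^{2s})^{1/2}\le C\,\E|G|^s$. With the Cauchy--Schwarz inequality and \eqref{e:AM}, we get
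\[
 \E|G^+(e_4,e')|^s\le CM\max_{|\tilde e-e|\le M+2}\E|G(\tilde e,e')|^s.
\]
We insert this into \eqref{e:iter}. For each $E\in J$, Proposition \ref{p:main} provides an $M$ for which the resulting prefactor is less than $1/2$. The prefactor is continuous in $E$, because \eqref{e:AM} gives uniform integrability. By compactness, finitely many values of $M$ serve all of $J$. Iteration proves \eqref{e:FM}.

\emph{Spectral measures.} Let $\mu_{ee'}$ be the spectral measure of $H^{(n)}$ for the vectors $w_eD^\top\delta_e$ and $w_{e'}D^\top\delta_{e'}$. By \eqref{e:dual}, its atoms are the residues of $E\mapsto G(e,e')$. We can write
\[
 G(e,e)=\frac1{r_e-\Gamma(E)},\qquad G(e,e')=\frac{X(E)}{r_e-\Gamma(E)},
\]
with real rational functions $\Gamma$ and $X$ that do not depend on $r_e$. For all but finitely many $r_e$, the atoms of $\mu_{ee}$ in $J$ are the solutions of $\Gamma(\lambda)=r_e$. Their masses are $1/|\Gamma'(\lambda)|$, and $\mu_{ee'}=X\mu_{ee}$. A change of variables gives
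\[
 \E\sum_{\lambda\in J}\mu_{ee}(\lambda)^{1-s}|\mu_{ee'}(\lambda)|^s=\E\int_J\rho(\Gamma(E))|X(E)|^s\d E\le C\int_J\E|G(e,e')|^s\d E.
\]
In the last step we used $\rho(\Gamma)\le C(1+|\Gamma|)^{-s}\le C\,\E_{r_e}|r_e-\Gamma|^{-s}$. For each atom we have $\mu_{ee'}^2\le\mu_{ee}\mu_{e'e'}$, and hence
\[
 \mu_{ee'}^2\le\bigl(\mu_{ee}^{1-s}|\mu_{ee'}|^s\bigr)\bigl(\mu_{e'e'}^{1-s}|\mu_{ee'}|^s\bigr).
\]
The Cauchy--Schwarz inequality and \eqref{e:FM} yield $\E|\mu_{ee'}|(J)\le C\mathrm e^{-c\,d_n(e,e')}$.

Now $H^{(n)}\delta_x=\sum_{e\ni x}\pm w_eD^\top\delta_e$, and $J$ is bounded away from zero. So the spectral measure $\mu^{(n)}_{xy}$ of $\delta_x$ and $\delta_y$ satisfies
\begin{align}\label{e:corr}
 \E|\mu_{xy}^{(n)}|(J)\le C\mathrm e^{-c\,d_n(x,y)}.
\end{align}

\begin{proof}[Proof of Theorem \ref{t:dyn}]
Since $H^{(n)}\to H$ strongly, $\mu^{(n)}_{xy}$ converges weakly to the spectral measure $\mu_{xy}$ of $H$. The total variation on an open set is lower semicontinuous under this convergence. Apply \eqref{e:corr} to a slightly larger interval and use Fatou's lemma. The supremum in \eqref{e:dyn} equals $|\mu_{xy}|(J)$.
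\end{proof}

\begin{proof}[Proof of Theorem \ref{t:pp}]
By \eqref{e:dyn}, a.s.\ $\sum_y\mathrm e^{c|x-y|/2}|\mu_{xy}|(J)<\infty$ for all $x$. The orbit of $\one_J(H)\delta_x$ under $\mathrm e^{\i tH}$ is thus precompact. By the RAGE theorem \cite[Ch.~2]{AW}, the spectrum in $J$ is pure point.

The projection of $\delta_x$ onto an eigenspace with eigenvalue in $J$ is bounded at $y$ by $|\mu_{xy}|(J)$, so it decays exponentially. These projections span the eigenspace, and Gram--Schmidt orthogonalization preserves exponential decay. We exhaust $(0,8)$ by countably many intervals $J$. Neither $0$ nor $8$ is an eigenvalue, since $0<\langle f,Hf\rangle\le|Df|^2<8|f|^2$ for $f\in\ell^2(\Z^2)\setminus\{0\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:box}]
The spectrum of $H^{(n)}$ is a.s.\ simple. Indeed, the discriminant is a polynomial in the conductances, and it is nonzero when they are positive exactly on a Hamiltonian path of $B_n$. Let $\Delta_k=\sum_{|x-y|>\ell}\psi_k^{(n)}(x)^2\psi_k^{(n)}(y)^2$. We use \eqref{e:corr} when $n-|x|\ge C\log n$, and bound the contribution of each other $x$ by one. The expected sum of $\Delta_k$ over the eigenvalues in $J$ is then at most $(C\mathrm e^{-c\ell}+o(1))|B_n|$. Every $k$ with $\Delta_k\le\delta$ is counted in the corollary.

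By convergence of moments, the expected empirical eigenvalue distribution of $H^{(n)}$ tends to $\E\mu_{00}$, which has no atom at $0$ or $8$. Choose $J$ so that the expected fraction of eigenvalues outside $J$ is eventually below $\delta/2$. Then choose $\ell$ large and apply Markov's inequality.
\end{proof}

\end{document}
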